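# A frequently hypercyclic operator $T$ such that $T\oplus T$ is not frequently hypercyclic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayart and Grivaux asked in 2006 whether $T\oplus T$ is frequently hypercyclic whenever $T$ is. We show that the answer is negative, even for invertible, chaotic, mixing operators on Hilbert space. More generally, given any $r_+,r_-\in\{0,1,2,\dots,\infty\}$, we construct such an operator $T$ for which the $n$-fold direct sum of $T$ is frequently hypercyclic exactly when $n\le r_+$, and that of $T^{-1}$ exactly when $n\le r_-$. The construction works on every separable Banach space containing a complemented copy of $c_0$ or $\ell_p$.

## 1. Introduction

Let $T$ be a bounded operator on a separable Banach space $X$ over $\mathbb K=\mathbb R$ or $\mathbb C$. A vector $x$ is *hypercyclic* for $T$ if its orbit is dense. It is *frequently hypercyclic* if $\{t\in\mathbb N:T^tx\in V\}$ has positive lower density for every non-empty open set $V$. The operator is called (frequently) hypercyclic if it has such a vector. It is *chaotic* if it is hypercyclic and has dense periodic points. It is *mixing* if, for all non-empty open $O,V$, we have $T^t(O)\cap V\ne\varnothing$ for all large $t$.

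A basic question of linear dynamics is which operations preserve dense orbits. Shkarin [13] derived the theorems on powers, rotations and semigroups from one theorem on direct sums with compact group rotations. He also proved that $\lambda_1T\oplus\dots\oplus\lambda_nT$ is cyclic when $T$ is supercyclic and the $\lambda_j$ are distinct non-zero scalars. On the other hand, De la Rosa and Read [6] solved Herrero's problem by constructing a hypercyclic $T$ for which $T\oplus T$ is not hypercyclic. Bayart and Matheron [3] obtained such examples on Hilbert space.

Frequent hypercyclicity is also preserved by powers and rotations (see [4]). The question for direct sums was posed by Bayart and Grivaux [1].

> **Problem.** If $T$ is frequently hypercyclic, must $T\oplus T$ be frequently hypercyclic?

It is described in [2] as "one of the most intriguing open problems regarding frequent hypercyclicity". The best previous results known to me are the following.

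* If $T$ is frequently hypercyclic, then $T\oplus T$ is hypercyclic (Grosse-Erdmann and Peris [9]).
* With upper density in place of lower density, the answer is positive, for all finite direct sums of copies of $T$ (Ernst, Esser and Menet [7]).
* There are two *different* frequently hypercyclic weighted shifts on $c_0$ whose direct sum is not frequently hypercyclic (Bayart, Grivaux, Matheron and Menet [2]).
* For the companion problem on inverses, Menet [12] constructed an invertible frequently hypercyclic operator on $\ell_1$ whose inverse is not frequently hypercyclic. His construction is specific to $\ell_1$. The inverse always has the upper density version of the property (Bayart and Ruzsa [5]).

Write $T^{\oplus n}$ for the direct sum of $n$ copies of $T$, and put
$$\mu(T)=\sup\{n\ge1:T^{\oplus n}\text{ is frequently hypercyclic}\},\qquad \sup\varnothing=0.$$
Frequent hypercyclicity passes to direct summands, so $T^{\oplus n}$ is frequently hypercyclic if and only if $n\le\mu(T)$. We show that $\mu(T)$ and $\mu(T^{-1})$ can be prescribed arbitrarily.

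**Theorem 1.** *Let $X$ be a real or complex separable Banach space containing a complemented subspace isomorphic to $c_0$ or to $\ell_p$, $1\le p<\infty$. For any $r_+,r_-\in\{0,1,2,\dots,\infty\}$ there is an invertible, chaotic, mixing operator $T$ on $X$ with*
$$\mu(T)=r_+\qquad\text{and}\qquad\mu(T^{-1})=r_-.$$

**Corollary 2.** *On every such space, and in particular on $\ell_2$:*

1. *There is a frequently hypercyclic $T$ such that $T\oplus T$ is not frequently hypercyclic.*
2. *For every $n\geq1$ there is $T$ such that $T^{\oplus n}$ is frequently hypercyclic and $T^{\oplus(n+1)}$ is not.*
3. *There is an invertible $T$ such that every $T^{\oplus n}$ is frequently hypercyclic and $T^{-1}$ is not.*

Part 1 solves the Problem. Part 2 contrasts with Furstenberg's theorem, by which hypercyclicity of $T\oplus T$ implies that of every $T^{\oplus n}$ (see [4]). The analogous implication for frequent hypercyclicity is asserted in [10]; part 2 with $n=2$ disproves it. Part 3 settles the inverse problem on Hilbert space. In Section 6 we also use a result of [13] to determine all frequently hypercyclic sums $\lambda_1T\oplus\dots\oplus\lambda_nT$ for our operators.

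**Idea of the proof.** We start from a weighted permutation operator whose orbits are bi-infinite lines and finite cycles. The weight along each line has high peaks separated by valleys. We add a nuclear perturbation, so that a unit mass travelling along a line is accompanied by a periodic orbit, which changes when the mass crosses a peak. On the first $r_+$ lines the mass is almost invisible in the valleys. This gives $r_+$ jointly frequently hypercyclic vectors.

The spacing of the peaks increases slowly. Hence, for any two distant positions on a line, there is a long range of times during which at least one of them has large weight. A set of positive lower density cannot avoid these ranges. It follows that every frequently hypercyclic vector is, up to an error bounded in each coordinate, a combination of the $r_+$ given vectors with coefficients holomorphic near the unit circle. Any $r_++1$ such combinations satisfy a linear relation, and this prevents their joint orbit from being dense.

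Prescribing an orbit through a triangular change of basis, and using commutativity as the final obstruction, are ideas from [6] and [3]. The finite cycles are in the spirit of the operators of Menet [11] and of Grivaux, Matheron and Menet [8]. The proof of Theorem 1 uses no results from these papers.

## 2. The construction

Throughout, $\mathbb N=\{1,2,\dots\}$. The letter $C$ denotes a constant that may change from line to line but does not depend on the running indices. Fix $r_+$ and $r_-$. Write $X\cong E\oplus F$, where $E$ is $c_0$ or $\ell_p$ and $F$ is separable. For Hilbert space, take $E=\ell_2$ and $F=\{0\}$.

### 2.1. Stages and blocks

For $s\ge1$ put
$$L_s=20s^2,\qquad N_s=20(s!)^2 .$$
Then $L_s$ divides both $N_s$ and $N_{s+1}$. Moreover $N_{s+1}/N_s\to\infty$ and $\log N_{s+1}=o(s^2)$.

The *stage* of $n\in\mathbb Z$ is $s(n)=s$ if $N_s\le|n|<N_{s+1}$, and $s(n)=0$ if $|n|<20$. The interval $[N_s,N_{s+1})$ is divided into *blocks* $[bL_s,(b+1)L_s)$. We call $b\geq1$ the *index* of the block. Its *core* is the set of integers within distance $s^2/2$ of its midpoint.

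If $s(n)=s\ge1$, put
$$\rho(n)=\operatorname{dist}(n,L_s\mathbb Z),\qquad
\tau(n)=9s^2+9(2s+1)\frac{|n|-N_s}{N_{s+1}-N_s}-\rho(n).$$
In stage $0$ put $\tau(n)=9$. The formulas for consecutive stages agree at their common endpoints, and $9(2s+1)\le N_{s+1}-N_s$. Hence $|\tau(n+1)-\tau(n)|\le2$ for all $n$. In stage $s\geq1$,
$$9s^2-\rho(n)\le\tau(n)\le 9(s+1)^2-\rho(n).\tag{2.1}$$

### 2.2. The space

For $k\ge1$ put $h_k=10^{2^k}$ and $P_k=2h_k+1$. Note that $h_{k+1}=h_k^2$ and $(k+2)!\le h_k$. Let $\Omega$ be the disjoint union of

* the set of *lines* $\Lambda=\{(i,n):i\in\mathbb N,\ n\in\mathbb Z\}$, and
* the *cycles* $\Gamma_k=\{[k,j]:j\in\mathbb Z/P_k\mathbb Z\}$, $k\ge1$.

Define a permutation $\sigma$ of $\Omega$ by $\sigma(i,n)=(i,n+1)$ and $\sigma[k,j]=[k,j+1]$. Put
$$\varphi_i(n)=\begin{cases}(1+|n|)^{-1}&\text{if } n\ge0 \text{ and } i\le r_+,\text{ or } n\le0\text{ and } i\le r_-,\\ 1+|n|&\text{otherwise,}\end{cases}$$
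and define a weight on $\Omega$ by
$$w(i,n)=\max\{2^{\tau(n)},\varphi_i(n)\},\qquad w[k,j]=2^{|j|}/k\quad(|j|\le h_k).$$
Since $\tau$ is $2$-Lipschitz and $\tau(n)\le9(s(n)+1)^2=o(|n|)$,
$$\frac14\le \frac{w(\sigma\omega)}{w(\omega)}\le4,\qquad \frac1{1+|n|}\le w(i,n)\le C2^{|n|/8}.\tag{2.2}$$

Up to isomorphism, $X$ is the space of pairs $y=((y(\omega))_{\omega\in\Omega},\,y_F)$ with $(w(\omega)y(\omega))_\omega\in E(\Omega)$ and $y_F\in F$, normed by
$$\|y\|=\|(w(\omega)y(\omega))_\omega\|_{E}+\|y_F\|.$$
We work in this model. In particular,
$$|y(\omega)|\le\|y\|/w(\omega).\tag{2.3}$$

Let $e_{i,n}$ and $f_{k,j}$ be the indicator vectors of $(i,n)$ and $[k,j]$, and set $f_{0,j}=0$. Supports always refer to the coordinates in $\Omega$. Let $M\supset F$ be the dense subspace of vectors with finite support. For $z\in M$ put
$$|z|_1=\sum_\omega|z(\omega)|+\|z_F\|.$$
Define $U$ by $(Uy)(\omega)=y(\sigma^{-1}\omega)$ and $(Uy)_F=y_F$. By (2.2), $U$ is bounded and invertible.

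### 2.3. Labels

Enumerate the finitely supported sequences of non-negative integers as $q_0,q_1,\dots$, with $q_0=0$. We define a label $\kappa(i,n)$ for each $(i,n)\in\Lambda$. In stage $0$ the label is $0$. If $s(n)=s\ge1$, let $\nu$ be the $2$-adic valuation of the index of the block containing $|n|$, and let $k=q_\nu(i)$. Put
$$\kappa(i,n)=\begin{cases}k&\text{if }k\ge1,\ h_k\le s\text{ and }i\le s,\\0&\text{otherwise.}\end{cases}$$
Thus $\kappa(i,\cdot)$ is even, is constant on blocks, and vanishes on blocks of odd index. Moreover,
$$\kappa(i,n)=k\ge1\quad\Longrightarrow\quad i\le s(n)\ \text{ and }\ h_k\le s(n)\le|n|/20.\tag{2.4}$$

### 2.4. The operator

Let $\mathcal D\subset M$ be the countable set of vectors whose coordinates have rational real and imaginary parts and whose $F$-component lies in a fixed countable dense subset of $F$. Choose a sequence $(d_k)_{k\ge1}$ in $M$ such that

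* every element of $\mathcal D$ occurs infinitely often;
* $|d_k|_1\le k$, and $d_k$ is supported in $\{(i,n):i\le k,\ |n|\le k\}\cup\Gamma_1\cup\dots\cup\Gamma_{k-1}$.

To obtain it, list $\mathcal D$ with infinite repetitions and insert enough zeros.

Define a linear map $\Theta:M\to M$ by
$$\Theta e_{i,n}=f_{\kappa(i,n),n},\qquad \Theta f_{k,j}=U^jd_k\quad(|j|\le h_k),\qquad\Theta|_F=0.$$
For $k\ge0$, let $M_k$ be the span of $F$, the $f_{l,j}$ with $l\le k$, and the $e_{i,n}$ with $\kappa(i,n)\le k$. These spaces increase to $M$. By (2.4),
$$U^jd_l\in M_{k-1}\qquad\text{whenever }1\le l\le k\text{ and }|j|\le10h_k.\tag{2.5}$$
Hence $\Theta M_0=\{0\}$, $\Theta M_k\subset M_k$ and $\Theta^2M_k\subset M_{k-1}$ for $k\geq1$. So $\Theta$ is nilpotent on each $M_k$, and
$$J=(I-\Theta)^{-1}=I+\Theta+\Theta^2+\cdots$$
is a linear bijection of $M$. It preserves each $M_k$ and is the identity on $F$. We define
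$$T=JUJ^{-1}\quad\text{on }M.$$

Put $x_{i,n}=Je_{i,n}$, $u_{k,j}=Jf_{k,j}$ and $v_k=Jd_k$. Then
$$Tx_{i,n}=x_{i,n+1},\qquad Tu_{k,j}=u_{k,j+1}.$$
We have $u_{0,j}=0$, and for $k\geq1$ the vector $u_{k,j}$ is $P_k$-periodic in $j$. The identity $J=I+J\Theta$ gives
$$x_{i,n}=e_{i,n}+u_{\kappa(i,n),n},\qquad u_{k,j}=f_{k,j}+T^jv_k\quad(|j|\le h_k).\tag{2.6}$$

Finally, let
$$\Omega_k=\{(i,n):i\le k,\ |n|\le2h_k\}\cup\Gamma_1\cup\dots\cup\Gamma_k.$$
These finite sets increase to $\Omega$.

**Lemma 3.** *For all $i,k\geq1$ and $j,n\in\mathbb Z$:*

(a) *$|u_{k,j}|_1\le h_k$, $\ |x_{i,n}|_1\le1+|n|$, and $|T^jv_k|_1\le k(h_k+|j|)$.*

(b) *If $|j|\le h_k+1$, then $T^jv_k$ is supported in $\Omega_k\setminus\Gamma_k$. For every $j$, the vector $u_{k,j}$ is supported in $\Omega_k$ and agrees with $f_{k,j}$ on $\Gamma_k$.*

(c) *If $l\le k$ and $|j|\le10h_k$, then $T^jv_l$ vanishes on $\Gamma_k$.*

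*Proof.* (a) We claim that $|Jz|_1\le(k+2)!\,|z|_1$ on $M_k$. This is clear for $k=0$. If it holds for $k-1$, then (2.5) and (2.6) give $|u_{k,j}|_1\le1+k(k+1)!$. When $\kappa(i,n)=k$ they give $|x_{i,n}|_1\le2+k(k+1)!\le(k+2)!$. This proves the claim, and with it the first bound.

The second bound follows from the first, (2.4) and (2.6). For the third, write $T^jv_k=JU^jd_k$. The first two bounds give $|JU^jd_k|_1\le k\max\{h_k,1+k+|j|\}\le k(h_k+|j|)$.

(b) For $|j|\le h_k+1$, the vector $JU^jd_k$ is a linear combination of an element of $F$, vectors $u_{l,m}$ with $l<k$, and vectors $x_{i,n}$ with $i\le k$ and $|n|\le2h_k$. For these $x_{i,n}$ we have $\kappa(i,n)<k$. Both assertions now follow from (2.6) by induction on $k$.

(c) By (2.5), $T^jv_l\in JM_{k-1}\subset M_{k-1}$. ∎

## 3. Boundedness and coordinate estimates

Let $K=T-U$ on $M$. It vanishes on $F$. By (2.6),
$$Ke_{i,n}=u_{\kappa(i,n+1),n+1}-u_{\kappa(i,n),n+1},$$
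$$Kf_{k,j}=0\quad(-h_k\le j<h_k),\qquad Kf_{k,h_k}=T^{-h_k}v_k-T^{h_k+1}v_k .$$
We single out two kinds of points $c\in\Omega$, called *cuts*.

* A *line cut* is a point $c=(i,n)$ with $\kappa(i,n)\ne\kappa(i,n+1)$. Put $D_c=Ke_{i,n}$ and $R(c)=1+|n|$.
* A *cycle cut* is a point $c=[k,h_k]$. Put $D_c=Kf_{k,h_k}$ and $R(c)=h_k$.

Then, for $y\in M$,
$$Ky=\sum_{c\text{ cut}}y(c)D_c.\tag{3.1}$$

Let $c=(i,n)$ be a line cut and $s=s(n)$. Labels are constant on blocks, so $\rho(n)\le1$ and $w(c)\ge2^{9s^2-1}$. By (2.4), $i\le s+1$, and each non-zero label $k$ occurring in $D_c$ satisfies $h_k\le s+1$. In particular, stage $s$ has at most $2(s+1)N_{s+1}$ line cuts, each with $R(c)\le N_{s+1}$. A cycle cut $c=[k,h_k]$ has $w(c)=2^{h_k}/k$. Since $\log N_{s+1}=o(s^2)$, we conclude that
$$\sum_{c}R(c)^3w(c)^{-\varepsilon}<\infty\qquad\text{for every }\varepsilon>0.\tag{3.2}$$

Lemma 3(a) bounds $|T^mD_c|_1$ by $2(s+1)$ for a line cut and by $2k(2h_k+1+|m|)$ for a cycle cut. In both cases,
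$$|T^mD_c|_1\le6R(c)^2(1+|m|)\qquad(m\in\mathbb Z).\tag{3.3}$$

**Lemma 4.** *$T$ extends to a bounded invertible operator on $X$, and (3.1) holds on $X$ with absolute convergence.*

*Proof.* We first check that
$$\|D_c\|+\|T^{-1}D_c\|\le Cw(c)^{1/2}.\tag{3.4}$$
By (2.2), the weight is at most $C2^{h_k/4}$ on $\Omega_k\setminus\Gamma_k$, and at most $C2^{h_k}$ on $\Omega_k$. By Lemma 3(a,b), the left side of (3.4) is therefore at most $C(s+1)2^{s+1}$ for a line cut in stage $s$. It is at most $Ch_k^22^{h_k/4}$ for the cut $[k,h_k]$. Both bounds imply (3.4).

By (2.3), (3.2) and (3.4), the series $\sum_cy(c)D_c$ and $\sum_cy(c)T^{-1}D_c$ converge absolutely and define bounded operators on $X$. These extend $K$ and $T^{-1}K$. Hence $T=U+K$ and $T^{-1}=U^{-1}-(T^{-1}K)U^{-1}$ are bounded on $M$. Their extensions are mutually inverse because $M$ is dense. ∎

The next lemma says that a fixed cycle coordinate grows subexponentially, and that $T$ acts on the coordinates in $\Gamma_k$ almost as a rotation for times comparable to the period.

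**Lemma 5.**

(a) *For each $\omega\in\bigcup_k\Gamma_k$ and $\varepsilon>0$ there is $C_{\omega,\varepsilon}$ such that*
$$|(T^ty)(\omega)|\le C_{\omega,\varepsilon}\,2^{\varepsilon|t|}\|y\|\qquad(y\in X,\ t\in\mathbb Z).$$

(b) *For all $y\in X$, $k\ge1$, $j\in\mathbb Z$ and $|t|\le4h_k$,*
$$\big|(T^ty)[k,j+t]-y[k,j]\big|\le C2^{-h_k}\|y\|.$$

*Proof.* For $t\ge1$,
$$T^t-U^t=\sum_{m=0}^{t-1}T^{t-1-m}KU^m,\qquad T^{-t}-U^{-t}=-\sum_{m=1}^{t}T^{m-t-1}KU^{-m}.$$
For a cut $c$, an integer $m$ and $0<\varepsilon\le1$, (2.2) and the bound $w[k,j]\geq1/k$ give
$$\frac1{w(\sigma^mc)}\le\min\Big\{\frac{4^{|m|}}{w(c)},\ R(c)(1+|m|)\Big\}\le4^{\varepsilon|m|}w(c)^{-\varepsilon}R(c)(1+|m|).$$
Combining these facts with (2.3), (3.1) and (3.3), we get, for all $t\in\mathbb Z$ and $\omega\in\Omega$,
$$\big|(T^ty)(\omega)-y(\sigma^{-t}\omega)\big|\le6(1+|t|)^34^{\varepsilon|t|}\|y\|\sum_{c\in\mathcal C(t,\omega)}R(c)^3w(c)^{-\varepsilon}.\tag{3.5}$$
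Here $\mathcal C(t,\omega)$ is the set of cuts $c$ such that $(T^mD_c)(\omega)\ne0$ for some $|m|\le|t|$.

(a) If $\omega\in\Gamma_k$, then $|y(\sigma^{-t}\omega)|\le k\|y\|$. The assertion follows from (3.2) and (3.5), because $\varepsilon$ can be taken arbitrarily small.

(b) Let $\omega\in\Gamma_k$, $|t|\le4h_k$ and $c\in\mathcal C(t,\omega)$. If $c$ is a line cut in stage $s$, then one of its two labels is at least $k$, by Lemma 3(b). Hence $s+1\ge h_k$. If $c=[l,h_l]$, then $l>k$ by Lemma 3(c). Hence $h_l\ge h_k^2$. In both cases $w(c)\ge2^{h_k^2/2}$.

Take $\varepsilon=1$ in (3.5). The right side is then at most
$$6(1+4h_k)^3\,2^{8h_k-h_k^2/4}\,\|y\|\sum_cR(c)^3w(c)^{-1/2}\le C2^{-h_k}\|y\|.\qquad∎$$

## 4. Frequently hypercyclic vectors

From now on $\theta\in\{+1,-1\}$, and $r_\theta$ means $r_+$ or $r_-$ accordingly.

**Proposition 6.**

(a) *The periodic vectors $u_{k,0}$, $k\ge1$, are dense in $X$.*

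(b) *If $n\in\mathbb N$ and $n\le r_\theta$, then $(x_{1,0},\dots,x_{n,0})$ is frequently hypercyclic for $(T^\theta)^{\oplus n}$.*

(c) *If $r_+\ge1$, then $T$ is mixing and chaotic.*

*Proof.* (a) For each finite $\Omega'\subset\Omega$, the map $J$ is continuous on the space of vectors supported in $\Omega'$, since it is the identity on $F$. Hence $J\mathcal D$ is dense in $JM=M$, and so in $X$. Every element of $J\mathcal D$ equals $v_k$ for infinitely many $k$, and $\|u_{k,0}-v_k\|=\|f_{k,0}\|=1/k$.

(b) On a core in stage $s$ we have $\rho\ge19s^2/2$. By (2.1),
$$\|e_{i,\theta t}\|=w(i,\theta t)\to0\quad\text{as }t\to\infty\text{ within the cores, for each }i\le r_\theta.\tag{4.1}$$

Fix $k_1,\dots,k_n\ge1$. Choose $\nu$ with $q_\nu=(k_1,\dots,k_n,0,\dots)$, and put $P=P_{k_1}\cdots P_{k_n}$. Let $B$ be the set of multiples of $P$ that lie in the core of a block whose index has $2$-adic valuation $\nu$. For large $t\in B$ and $i\le n$ we have $\kappa(i,\theta t)=k_i$. By (2.6) and (4.1),
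$$T^{\theta t}x_{i,0}=e_{i,\theta t}+u_{k_i,0}\longrightarrow u_{k_i,0}\qquad(t\to\infty,\ t\in B).$$
By (a), it remains to show that $B$ has positive lower density.

For large $s$, each core in stage $s$ contains at least $s^2/(2P)$ multiples of $P$. Any $2^{\nu+2}L_s$ consecutive integers in $[N_s,N_{s+1})$ contain a whole block whose index has valuation $\nu$. Hence any $\ell$ consecutive integers in $[N_s,N_{s+1})$ contain at least $\eta\ell-s^2$ elements of $B$, where $\eta=(40\cdot2^{\nu+2}P)^{-1}$. For $N_s\le N<N_{s+1}$, apply this to $[N_{s-1},N_s)$ and to $[N_s,N]$. We obtain
$$\#(B\cap[1,N])\ge\eta(N-N_{s-1})-2s^2=(\eta-o(1))N.$$

(c) Fix $k\geq1$. We claim that there are vectors $z_t\to0$ with $T^tz_t\to u_{k,0}$ as $t\to\infty$. Choose $\nu\geq1$ with $q_\nu=(k,0,\dots)$. Given a large $t$, choose $s$ with $L_s\le t<L_{s+1}$. Stage $s$ contains two consecutive blocks such that the index of the second has valuation $\nu$. The index of the first is then odd.

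Let $m$ be a multiple of $P_k$ within distance $P_k$ of the midpoint of the second block. Since $t-L_s<20(2s+1)$, for large $t$ the points $m-t$ and $m$ lie in the cores of the first and second block respectively. Put $z_t=x_{1,m-t}=e_{1,m-t}$. Then $T^tz_t=e_{1,m}+u_{k,0}$, and the claim follows from (4.1).

Now let $O,V$ be non-empty open sets, and let $z\in O$ be periodic. For each of the finitely many points $z'$ in the orbit of $z$, choose $k$ with $z'+u_{k,0}\in V$, and take the corresponding vectors $z_t$. For all large $t$ with $T^tz=z'$ we have $z+z_t\in O$ and $T^t(z+z_t)\in V$. So $T$ is mixing. It is chaotic by (a) and (b). ∎

## 5. The obstruction

Call $y\in X$ *frequently bounded* for $T^\theta$ if $\sup_{t\in B}\|T^{\theta t}y\|<\infty$ for some set $B\subset\mathbb N$ of positive lower density. Every frequently hypercyclic vector is frequently bounded.

Let $\mathcal R$ be the set of sequences $a:\mathbb Z\to\mathbb K$ such that $|a(n)|=O(2^{-\varepsilon|n|})$ for some $\varepsilon>0$. It is a commutative unital ring under convolution. It is an integral domain, because $a\mapsto\sum_na(n)\zeta^n$ embeds it in the ring of germs of holomorphic functions along the unit circle.

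**Proposition 7.** *Suppose that $r=r_\theta<\infty$ and that $y$ is frequently bounded for $T^\theta$. Then there are $a_1,\dots,a_r\in\mathcal R$ such that*
$$\sup_{t\in\mathbb Z,\ \omega\in\Omega}\Big|(T^ty)(\omega)-\sum_{i=1}^r\sum_{n\in\mathbb Z}a_i(n)\,x_{i,n+t}(\omega)\Big|<\infty.$$

*Proof.* Fix $B$ as in the definition. Constants in this proof may depend on $y$ and $B$.

**Step 1: the cycle coordinates decay exponentially.** Choose $0<\delta<1$ such that $\#(B\cap[1,h_k])>2\delta h_k+1$ for all large $k$. Fix such a $k$ and any $j$. The residues $j+\theta t$ modulo $P_k$, for $t\in B\cap[1,h_k]$, are distinct. So one of them has no representative in $[-\delta h_k,\delta h_k]$. For this $t$ we have $w[k,j+\theta t]\ge2^{\delta h_k}/k$. By (2.3) and Lemma 5(b),
$$|y[k,j]|\le Ck2^{-\delta h_k}+C2^{-h_k}.$$
Put $\gamma=\delta/2$. Apply Lemma 5(b) again, and enlarge $C$ to cover the finitely many small $k$. This gives
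$$|(T^ty)[k,j]|\le C2^{-\gamma h_k}\qquad\text{for all }k,\ j\text{ and }|t|\le4h_k.\tag{5.1}$$

**Step 2: coordinates on which $T$ acts as a shift.** Let $\Pi$ denote restriction to $\Lambda$. For $z\in X$ with $\sum_{k}\sum_{|j|\le h_k}k|z[k,j]|<\infty$, define functions on $\Lambda$ by
$$Qz=\sum_k\sum_{|j|\le h_k}z[k,j]\,\Pi U^jd_k,\qquad Az=\Pi z-Qz.$$
The series converges in $\ell_1(\Lambda)$, since $|d_k|_1\le k$. Its terms with index $k$ are supported in $\{(i,n):|n|\le2h_k\}$. By (5.1), $AT^ty$ is defined for every $t\in\mathbb Z$.

On $M$ we have $A=\Pi(I-\Theta)=\Pi J^{-1}$. Hence, for $z\in M$,
$$(AT^tz)(i,n+t)=(Az)(i,n).\tag{5.2}$$
We show that (5.2) also holds for $z=y$. Let $y^{(N)}\in M$ be obtained from $y$ by setting the coordinates outside $\Omega_N$ equal to zero. Then $y^{(N)}\to y$ and $\|y^{(N)}\|\le\|y\|$. Fix $t$. We have $T^ty^{(N)}\to T^ty$ coordinatewise. For all $k$ with $4h_k\ge|t|$, Lemma 5(b) and (5.1) give
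$$|(T^ty^{(N)})[k,j]|\le|y[k,j-t]|+C2^{-h_k}\|y\|\le C2^{-\gamma h_k},$$
uniformly in $N$. By dominated convergence, $AT^ty^{(N)}\to AT^ty$ coordinatewise. So (5.2) holds for $y$.

Put $a=Ay$. Then (5.2) reads
$$a(i,n)=(T^ty)(i,n+t)-(QT^ty)(i,n+t).$$
Suppose that $|t|\ge2|n|$, so that $|n+t|\ge|t|/2$. Only those $k$ with $4h_k\ge|t|$ contribute to the last term, and (5.1) applies to them. The last term is therefore bounded by
$$C\sum_{k:\,4h_k\ge|t|}kP_k2^{-\gamma h_k}\le C2^{-\gamma|t|/8}.$$
Using (2.3) for the first term, we obtain
$$|a(i,n)|\le\frac{C}{w(i,n+\theta t)}+C2^{-\gamma t/8}\qquad(t\in B,\ t\ge2|n|).\tag{5.3}$$

**Step 3: $a$ is supported on $r$ lines and decays exponentially.** If $i>r$, then $w(i,n+\theta t)\ge1+|n+\theta t|$ for large $t$. Letting $t\to\infty$ in (5.3) gives $a(i,n)=0$.

Let $i\le r$ and put $a_i=a(i,\cdot)$. We show that $a_i\in\mathcal R$. We may assume that $a_i(n_0)\ne0$ for some $n_0$. Given $n$ with $|n|$ large, choose $s$ such that
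$$10s^2\le|n-n_0|<10(s+1)^2.$$
Since $B$ has positive lower density and $N_{s+1}/N_s\to\infty$, there is $t\in B$ with $2N_s\le t\le N_{s+1}/2$. As $s$ is large, $|n|,|n_0|\le N_s$. So (5.3) applies to both $n$ and $n_0$, and both $n+\theta t$ and $n_0+\theta t$ have stage $s$.

For every real $\xi$,
$$\operatorname{dist}(\xi,L_s\mathbb Z)+\operatorname{dist}(\xi\pm10s^2,L_s\mathbb Z)=10s^2.$$
Consequently, for large $s$,
$$\rho(n+\theta t)+\rho(n_0+\theta t)\le10s^2+10(2s+1)\le12s^2.$$
One of the two summands is at most $6s^2$. By (2.1), the corresponding weight is at least $2^{3s^2}$. Now (5.3) gives
$$\min\{|a_i(n)|,|a_i(n_0)|\}\le C2^{-3s^2}+C2^{-\gamma N_s/4}\le C2^{-3s^2}.$$
For large $|n|$ the right side is smaller than $|a_i(n_0)|$, and $3s^2\ge|n|/4$. Hence $|a_i(n)|\le C2^{-|n|/4}$ for large $|n|$, and $a_i\in\mathcal R$.

**Step 4: the expansion.** For a function $z$ on $\Omega$ put
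$$\|z\|_*=\sum_{i,n}(1+|n|)\,|z(i,n)|+\sum_{k}\sum_{|j|\le h_k}h_k|z[k,j]|.$$
By (5.1),
$$\sum_{i,n}(1+|n|)|(Qy)(i,n)|\le C\sum_kkP_k(1+2h_k)2^{-\gamma h_k}<\infty.$$
Since $\Pi y=a+Qy$, Step 3 shows that $\sum_{i,n}(1+|n|)|y(i,n)|<\infty$. From $J^{-1}=I-\Theta$ and (2.4), ignoring $F$-components, we have
$$\|J^{-1}e_{i,n}\|_*\le2(1+|n|),\qquad\|J^{-1}f_{k,j}\|_*\le h_k+k(1+2h_k).$$
These bounds and (5.1) show that the restrictions of $J^{-1}y^{(N)}$ to $\Omega$ converge in $\|\cdot\|_*$ to a function $\tilde a$. Its restriction to $\Lambda$ is $\lim_N Ay^{(N)}=a$.

Evaluate the identity $T^ty^{(N)}=JU^tJ^{-1}y^{(N)}$ at $\omega$. By Lemma 3(a),
$$|x_{i,n+t}(\omega)|\le(1+|n|)(1+|t|),\qquad|u_{k,j+t}(\omega)|\le h_k.$$
We may therefore let $N\to\infty$, and we obtain
$$(T^ty)(\omega)=\sum_{i=1}^r\sum_na_i(n)\,x_{i,n+t}(\omega)+\sum_{k}\sum_{|j|\le h_k}\tilde a[k,j]\,u_{k,j+t}(\omega).$$
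The last double sum is bounded by $\|\tilde a\|_*$, independently of $t$ and $\omega$. ∎

**Proposition 8.** *Suppose that $r=r_\theta<\infty$ and that each of $y_0,\dots,y_r$ is frequently bounded for $T^\theta$. Then there is a non-zero continuous linear functional $\Phi$ on $X^{r+1}$ such that*
$$\sup_{t\in\mathbb Z}|\Phi(T^ty_0,\dots,T^ty_r)|<\infty.$$
*In particular, $(y_0,\dots,y_r)$ is not hypercyclic for $(T^\theta)^{\oplus(r+1)}$.*

*Proof.* Let $(a_{l,1},\dots,a_{l,r})\in\mathcal R^r$ be given by Proposition 7 for $y_l$. These $r+1$ vectors are linearly dependent over the field of fractions of $\mathcal R$. Clearing denominators, we find $p_0,\dots,p_r\in\mathcal R$, not all zero, with
$$\sum_{l=0}^rp_l*a_{l,i}=0\qquad(1\le i\le r).\tag{5.4}$$
When $r=0$, take any $p_0\ne0$.

Choose $l_0$ and $j$ with $p_{l_0}(j)\ne0$. Since $p_{l_0}$ is summable, for some large $k$ we have
$$\sum_{m\equiv j\ (\mathrm{mod}\ P_k)}p_{l_0}(m)\ne0.\tag{5.5}$$
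Put $\omega=[k,j]$ and
$$\Phi(z_0,\dots,z_r)=\sum_{l=0}^r\sum_{m\in\mathbb Z}p_l(m)\,(T^mz_l)(\omega).$$
By Lemma 5(a), $\Phi$ is a continuous linear functional. If $z_{l_0}=u_{k,0}$ and the other $z_l$ vanish, then by Lemma 3(b) the value of $\Phi$ is the sum in (5.5). So $\Phi\ne0$.

By Proposition 7,
$$(T^ty_l)(\omega)=\sum_{i=1}^r\sum_na_{l,i}(n)\,x_{i,n+t}(\omega)+\beta_l(t),$$
where each $\beta_l$ is bounded on $\mathbb Z$. Since $|x_{i,n}(\omega)|\le1+|n|$, the sums below converge absolutely and may be rearranged:
$$\Phi(T^ty_0,\dots,T^ty_r)=\sum_{i=1}^r\sum_n\Big(\sum_{l=0}^rp_l*a_{l,i}\Big)(n)\,x_{i,n+t}(\omega)+\sum_{l=0}^r\sum_mp_l(m)\beta_l(m+t).$$
The first term vanishes by (5.4). The second is bounded in $t$. ∎

Thus, when $r_+=1$, no pair of frequently hypercyclic vectors of $T$ is even hypercyclic for $T\oplus T$.

## 6. Proof of Theorem 1, and sums of scalar multiples

*Proof of Theorem 1.* Suppose first that $r_+\ge1$, and let $T$ be the operator constructed above. It is invertible by Lemma 4. By Proposition 6 it is mixing and chaotic, and $\mu(T^\theta)\ge r_\theta$ for both signs.

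Suppose that $r_\theta<\infty$. The components of a frequently hypercyclic vector for $(T^\theta)^{\oplus(r_\theta+1)}$ would be frequently bounded for $T^\theta$. Proposition 8 shows that no such vector exists. Hence $\mu(T^\theta)=r_\theta$.

If $r_+=0$ and $r_-\ge1$, take the inverse of the operator obtained for the pair $(r_-,0)$.

If $r_+=r_-=0$, use $X\cong E\oplus X$, which follows from $E\cong E\oplus E$. Take the direct sum of an operator on $E$ for the pair $(1,0)$ and an operator on $X$ for the pair $(0,1)$. This sum is invertible, mixing and chaotic. Both it and its inverse have a direct summand that is not frequently hypercyclic. ∎

Corollary 2 follows by taking $r_+=1$, $r_+=n$ and $(r_+,r_-)=(\infty,0)$ respectively.

We finish with the sums of scalar multiples studied in [13].

**Proposition 9.** *Let $\mathbb K=\mathbb C$, and let $T$ be the operator of Section 2. Then $\lambda_1T\oplus\dots\oplus\lambda_nT$ is frequently hypercyclic if and only if $n\le r_+$ and $|\lambda_1|=\dots=|\lambda_n|=1$.*

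*Proof.* If $|\lambda|<1$, Lemma 5(a) shows that a fixed cycle coordinate tends to zero along every orbit of $\lambda T$. So $\lambda T$ is not hypercyclic. If $|\lambda|>1$, the same argument applies to $(\lambda T)^{-1}$. The inverse of an invertible hypercyclic operator is hypercyclic (see [4]), so again $\lambda T$ is not hypercyclic. Hence all the $\lambda_j$ must be unimodular.

Let $G$ be the compact group of operators $\lambda_1I\oplus\dots\oplus\lambda_nI$ with all $|\lambda_j|=1$. Let $S$ be any direct sum of $n$ operators on $X$, let $\Delta\in G$, and put $S'=\Delta S$. Since $\mu(T)=r_+$, it suffices to show that every frequently hypercyclic vector $y$ for $S$ is frequently hypercyclic for $S'$.

By [13, Proposition 4.9], $S$ and $S'$ have the same hypercyclic vectors. Let $V\subset X^n$ be non-empty and open. For each $g\in G$ there is then $m\geq0$ with $g(S')^my\in V$. By continuity and compactness, there are a neighbourhood $O$ of $y$ and an integer $m_0$ such that each $g\in G$ satisfies $g(S')^m(O)\subset V$ for some $0\le m\le m_0$. Whenever $S^ty\in O$, it follows that
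$$(S')^{t+m}y=\Delta^t(S')^mS^ty\in V\qquad\text{for some }0\le m\le m_0.$$
So the visits of the $S'$-orbit of $y$ to $V$ have positive lower density. ∎

In particular, for $r_+=1$ the operator $T$ is frequently hypercyclic, while $\lambda_1T\oplus\lambda_2T$ is not frequently hypercyclic for any scalars $\lambda_1,\lambda_2$.
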